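\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\grads}{\nabla^{s}}
\newcommand{\Xsp}{\widetilde X^{s,p}(\Omega)}
\newcommand{\eps}{\varepsilon}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\kk}{\mathsf{k}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\title[Boundary behavior for the Bessel $(p,s)$-Laplacian]{Exact boundary behavior and the Pohozaev identity for the Bessel $(p,s)$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
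We determine the boundary behavior of solutions to the Dirichlet problem for the Bessel $(p,s)$-Laplacian, $\dv^s(|\grads u|^{p-2}\grads u)$, where $\grads$ is the Riesz fractional gradient. Let $d\ge1$, $p\in(1,\infty)$ and $s\in(0,1)$, let the domain be of class $C^{1,\alpha}$ and the source be Lipschitz, and denote by $\delta$ the distance to the boundary. We prove that
\[
\frac{u}{\delta^{s}\,|\log\delta|^{2/p-1}}
\]
has a nontangential limit at every boundary point outside a set of Hausdorff dimension less than $d-1$. This trace belongs to $L^p$ and gives the boundary term in a Pohozaev identity and in a Hadamard formula, both with explicit constant. In contrast with the fractional $p$-Laplacian, $C^s$ regularity therefore fails for $p<2$ and the Hopf bound $u\ge c\,\delta^s$ fails for $p>2$. We also show that finite elements of any degree on quasi-uniform meshes cannot converge faster than $h^{1/p}|\log h|^{2/p-1}$ unless the trace vanishes.
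\end{abstract}

\maketitle

\section{Introduction}

Models with long-range interactions lead to energies that depend on derivatives of fractional order. The Riesz fractional gradient $\grads$, studied in \cite{SS,CS}, allows one to write such energies in the same form as in the classical calculus of variations, and it has been used for this purpose in elasticity \cite{BCM}. A basic question about the resulting Dirichlet problems is how their solutions behave at the boundary. The answer determines their global regularity, their response to changes of the domain, and the accuracy of numerical methods \cite{AB}.

For the fractional Laplacian, Ros-Oton and Serra showed that $u/\delta^s$ extends continuously to the boundary, where $\delta$ is the distance to it \cite{RS1,RS3}. They also proved that this trace gives the boundary term in the Pohozaev identity \cite{RS2}, and it plays the same role in the Hadamard formula \cite{DFW}. For the fractional $p$-Laplacian, which is associated with the Gagliardo seminorm, the relevant quotient is again $u/\delta^s$. We refer to \cite{IMS,IM} for its continuity, to \cite{DQ} for the Hopf lemma, and to \cite{Or} for a recent Pohozaev identity.

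Much less is known about the nonlinear operator built from $\grads$, for which the barrier arguments behind these results are not available. Schikorra, Shieh and Spector \cite{SSS} proved interior regularity by a reduction to the classical $p$-Laplace equation. Borthagaray, Del Pezzo and Rueda Ni\~no \cite{BDR} obtained global Besov estimates, and Borthagaray and Rueda Ni\~no \cite{BR} used them to analyze a finite element method. To our knowledge, the boundary profile has not been identified for any $p\ne2$, even on an interval.

In this paper we consider the solution of
\begin{equation}\label{eq:problem}
\left\{\begin{aligned}
-\dv^s\big(|\grads u|^{p-2}\grads u\big)&=f&&\text{in }\Omega,\\
u&=0&&\text{in }\Omega^c,
\end{aligned}\right.
\end{equation}
in a bounded $C^{1,\alpha}$ domain $\Omega\subset\R^d$. Our main result is that, for all $d$, $p$ and $s$,
\begin{equation}\label{eq:intro}
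u(x)=\big(\tau(z)+o(1)\big)\,\delta(x)^s\,|\log\delta(x)|^{\frac2p-1}
\end{equation}
as $x\to z$ nontangentially, for all $z\in\partial\Omega$ outside a small exceptional set. We also prove Pohozaev and Hadamard formulas in which $|\tau|^p$ is the boundary density. They show that $\tau\not\equiv0$ when $f\equiv1$, so that \eqref{eq:intro} is sharp in every such domain.

The exponent of the logarithm comes from a conservation law. The $s$-gradient of $(x_d)_+^s$ has a logarithmic singularity; the analogous fact for $(-\Delta)^{s/2}$ is central in \cite{RS2}. We show that the energy cost of translating $u$ converges to a density on $\partial\Omega$. Where this density is positive, $|\grads u|^{p/2}$ gains asymptotically the same amount on each dyadic scale. Thus $|\grads u|$ grows like $|\log\delta|^{2/p}$, while $u/\delta^s$ is proportional to the increment of $\grads u$ from one scale to the next. To exclude cancellation between scales we use a maximum principle that holds for the fractional gradient of one-dimensional solutions. The use of localized translations comes from Savar\'e \cite{Sa} and its nonlocal versions \cite{BN,BDR}, and our interior estimate follows \cite{SSS}.

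The paper is organized as follows. Section~\ref{sec:setting} fixes the setting and states the main results. Section~\ref{sec:translations} proves an identity for translations and constructs a measure on $\partial\Omega$. Section~\ref{sec:reduction} shows that this measure has a density and that $\grads u$ is almost one-dimensional near most boundary points. Section~\ref{sec:blowup} contains the blow-up analysis and the proof of \eqref{eq:intro}. Section~\ref{sec:variations} treats domain variations, and Section~\ref{sec:FE} derives a lower bound for finite element errors. The explicit one-dimensional calculations are in Appendix~\ref{app}.

\section{The Bessel $(p,s)$-Laplacian: setting and main results}\label{sec:setting}

Throughout, $d\ge1$, $p\in(1,\infty)$ and $s\in(0,1)$. We set
\[
a=\frac{1-s}2,\qquad \kappa=\min\{s,1-s\},\qquad \gamma=\frac1{\max\{p,p'\}},\qquad c_s=\frac{\Gamma(1+s)}{\pi}\cos\frac{\pi s}2 .
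\]

\subsection{Fractional calculus operators}

The operators $\grads$ and $(-\Delta)^a$ are the Fourier multipliers with symbols $i\xi|\xi|^{s-1}$ and $|\xi|^{1-s}$. Their kernels are smooth away from the origin and homogeneous of degrees $-d-s$ and $-d-1+s$. The space $X^{s,p}=\{v\in L^p(\R^d):\grads v\in L^p\}$ is the Bessel potential space \cite{SS}, and $\Xsp$ consists of its elements that vanish a.e.\ in $\Omega^c$.

If $v\in X^{s,p}$ has compact support, then $\grads v$ is curl-free and integrable, it has zero integral, and
\begin{equation}\label{eq:calculus}
\nabla v=(-\Delta)^a\grads v,\qquad v=\int_{\R^d} K(\cdot-y)\cdot\grads v(y)\,dy,\qquad K(x)=c(d,s)\frac{x}{|x|^{d+1-s}};
\end{equation}
see \cite{SS,CS}. Since $\|K(\cdot+h)-K\|_{L^1}=C|h|^s$, it follows that
\begin{equation}\label{eq:modulus}
\|v(\cdot+h)-v\|_{L^p}\le C|h|^s\|\grads v\|_{L^p}.
\end{equation}

\subsection{Dirichlet problem}

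Let $\Omega$ be a bounded $C^{1,\alpha}$ domain, $\alpha\in(0,1]$. We denote by $\nu$ the \emph{inner} unit normal and by $S$ the surface measure, and we write $\delta=\dist(\cdot,\partial\Omega)$. Let $f$ be Lipschitz on $\overline\Omega$, extended to a compactly supported Lipschitz function on $\R^d$. The weak solution $u$ of \eqref{eq:problem} is the unique minimizer over $\Xsp$ of
\[
J(v)=\frac1p\int_{\R^d}|\grads v|^p\,dx-\int_{\R^d}fv\,dx .
\]
It satisfies
\begin{equation}\label{eq:weak}
\int_{\R^d}|\grads u|^{p-2}\grads u\cdot\grads v\,dx=\int_\Omega fv\,dx\qquad\forall v\in\Xsp,
\end{equation}
and we write $\mathcal E(\Omega)=J(u)$. Both $u$ and $\grads u$ are continuous in $\Omega$; see Lemma~\ref{lem:interior}. We say that $x\to z\in\partial\Omega$ nontangentially if $x\in\Omega$ and $|x-z|/\delta(x)$ stays bounded.

\begin{theorem}[Boundary behavior]\label{thm:main}
There exist $\eps=\eps(d,p,\alpha)>0$, a set $Z\subset\partial\Omega$ and a function $\tau\in L^p(\partial\Omega)$ such that, for every $z\in\partial\Omega\setminus Z$,
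\[
\frac{u(x)}{\delta(x)^s|\log\delta(x)|^{2/p-1}}\to\tau(z),\qquad
\frac{\grads u(x)}{|\log\delta(x)|^{2/p}}\to\frac{p\,c_s}2\,\tau(z)\,\nu(z)
\]
as $x\to z$ nontangentially. The set $Z$ is empty if $d=1$, and it has zero Hausdorff measure of dimension $d-1-\eps$ if $d\ge2$.
\end{theorem}

\begin{theorem}[Hadamard and Pohozaev formulas]\label{thm:pohozaev}
Let
\[
C_{s,p}=\frac{p-1}2\,\Gamma(1+s)^2\Big(\frac{p\,c_s}2\Big)^{p-2}.
\]
If $T_t$ is the flow of a vector field $Y\in C_c^\infty(\R^d;\R^d)$, then
\begin{equation}\label{eq:hadamard}
\frac{d}{dt}\,\mathcal E(T_t(\Omega))\Big|_{t=0}=C_{s,p}\int_{\partial\Omega}|\tau|^p\,Y\cdot\nu\,dS .
\end{equation}
Moreover,
\begin{equation}\label{eq:pohozaev}
\Big(\frac d{p'}+s\Big)\int_\Omega fu\,dx+\int_\Omega u\;x\cdot\nabla f\,dx=-C_{s,p}\int_{\partial\Omega}|\tau|^p\,x\cdot\nu\,dS .
\end{equation}
\end{theorem}

For $p=2$ the logarithm in the quotient for $u$ disappears and $C_{s,2}=\Gamma(1+s)^2/2$, in agreement with \cite{RS2}. For $p\ne2$ we have the following consequences.

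\begin{corollary}\label{cor:main}
\begin{enumerate}
\item If $p>2$, then for every Lipschitz $f$ the quotient $u/\delta^s$ tends to zero nontangentially at each point of $\partial\Omega\setminus Z$.
\item If $f\equiv1$ in $\Omega$, then $\tau\ne0$ on a set of positive surface measure. In particular, $u\notin C^s(\R^d)$ if $p<2$.
\item If moreover $\Omega$ is the unit ball, then $\tau$ is a nonzero constant, \eqref{eq:intro} holds as $|x|\to1$, and $C_{s,p}|\tau|^pS(\partial\Omega)=(d/p'+s)\int_\Omega u\,dx$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:main}. For $f\equiv1$, the left side of \eqref{eq:pohozaev} equals $(d/p'+s)\|\grads u\|_{L^p}^p>0$. In the ball, $u$ is radial by uniqueness.
\end{proof}

\begin{remark}
We do not prove that $Z$ is empty when $d\ge2$, and we do not determine the sign of $\tau$ when $f\ge0$.
\end{remark}

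\subsection{Notation and elementary inequalities}

For $\xi,\zeta\in\R^d$ and $b>0$ let
\[
P_b(\xi)=|\xi|^{b-1}\xi,\qquad F(\xi)=\frac{|\xi|^p}p,\qquad A=P_{p-1},
\]
\[
D(\xi,\zeta)=F(\xi)-F(\zeta)-A(\zeta)\cdot(\xi-\zeta).
\]
We use the fields
\[
G=\grads u,\qquad V=P_{p/2}(G),\qquad \sigma=A(G),
\]
so that $G=P_{2/p}(V)$ and $\sigma=P_{2/p'}(V)$. The equivalences
\begin{equation}\label{eq:equiv}
|P_b(\xi)-P_b(\zeta)|\simeq(|\xi|+|\zeta|)^{b-1}|\xi-\zeta|,\qquad
D(\xi,\zeta)\simeq|P_{p/2}(\xi)-P_{p/2}(\zeta)|^2
\end{equation}
are standard \cite{DE}. The first one and H\"older's inequality give, for $q\in\{p,p'\}$ and on any measure space,
\begin{equation}\label{eq:holder}
\|P_{2/q}(V_1)-P_{2/q}(V_2)\|_{L^q}\le C\|V_1-V_2\|_{L^2}^{2\gamma}\big(\|V_1\|_{L^2}+\|V_2\|_{L^2}\big)^{2/q-2\gamma}.
\end{equation}
It also gives
\begin{equation}\label{eq:shift}
|P_b(m+w)-P_b(m)|\le C(1+|m|)^{b-1}(1+|w|)^2\qquad(0<b<2).
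\end{equation}
Given a center $z$, clear from the context, we measure tails by
\[
[\varphi]_{q,r}=\sum_{i\ge0}2^{-i\kappa}\Big(\fint_{B_{2^ir}(z)}|\varphi|^q\Big)^{1/q}.
\]
Constants $C$ may depend on $d,s,p,\Omega,f$ and on finitely many derivatives of the cut-off functions involved. Integrals without a domain are over the whole space.

\section{Translations and a boundary measure}\label{sec:translations}

Our first purpose is to compute, to first order, the energy cost of translating $u$. The nonlocality enters through the commutator
\[
S_\eta\varphi=\eta\nabla\varphi-\grads\big(\eta(-\Delta)^a\varphi\big)=[\eta,\grads](-\Delta)^a\varphi .
\]

\begin{lemma}\label{lem:commutator}
Let $\eta=\eta_0((\cdot-z)/r)$ with $\eta_0\in C_c^\infty(B_4)$. Then $S_\eta$ extends to a bounded operator from $L^p$ to $L^1\cap L^p$, and
\[
\Big|\int\Sigma\cdot S_\eta\varphi\,dx\Big|\le Cr^{d-1}[\Sigma]_{p',r}[\varphi]_{p,r}.
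\]
\end{lemma}

\begin{proof}
By scaling, let $z=0$ and $r=1$. Cut off the kernels smoothly to write $\grads=\mathcal N_0+\mathcal R_0$ and $(-\Delta)^a=\mathcal N_1+\mathcal R_1$. Here $\mathcal N_0$ and $\mathcal N_1$ have kernels supported in $B_1$ and symbols in the classes $S^s_{1,0}$ and $S^{1-s}_{1,0}$. The kernels of $\mathcal R_0$ and $\mathcal R_1$ are smooth and, with all their derivatives, are $O((1+|x|)^{-d-\kappa})$.

The operator $[\eta,\mathcal N_0]\mathcal N_1$ is pseudodifferential of order zero, hence bounded on $L^p$ \cite[Ch.~VI]{St}. Its kernel is supported in $B_6\times B_6$. Each remaining term is $\eta\mathcal T_0\mathcal T_1$ or $\mathcal T_0\eta\mathcal T_1$, where $\mathcal T_i\in\{\mathcal N_i,\mathcal R_i\}$ and at least one factor is smoothing. Its kernel is therefore bounded by $C(1+|x|)^{-d-\kappa}(1+|y|)^{-d-\kappa}$. The claims follow.
\end{proof}

For $\eta\in C_c^\infty(\R^d)$ and $h\in\R^d$ we define the bilinear expression
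\begin{equation}\label{eq:Lambda}
\Lambda(\eta,h)=\int(h\cdot\nabla\eta)F(G)\,dx+\int\sigma\cdot S_\eta(h\cdot G)\,dx+\int(-\Delta)^a(f\eta)\;h\cdot G\,dx .
\end{equation}

\begin{proposition}\label{prop:translation}
Let $z\in\R^d$, $r\le1$, and let $\eta$ be as in Lemma~\ref{lem:commutator}. Suppose that $0<|h|\le r$ and that $h\cdot\nu>0$ on $\partial\Omega\cap B_{5r}(z)$. Then, for every $\xi\in\R^d$,
\begin{multline}\label{eq:translation}
\Big|\int\eta\,D\big(G(\cdot-h),G\big)\,dx-\Lambda(\eta,h)\Big|
\le C|h|r^{d-1}\bigg(\frac{|h|}r\fint_{B_{5r}(z)}D(G,\xi)\\
+\big(r^s+[\sigma-A(\xi)]_{p',r}\big)\sup_{|k|\le|h|}[G(\cdot-k)-G]_{p,r}\bigg).
\end{multline}
\end{proposition}

\begin{proof}
A segment in $B_{5r}(z)$ with direction $h$ cannot leave $\Omega$. Hence $v=\eta\,(u(\cdot-h)-u)$ belongs to $\Xsp$. Write $G^t=G(\cdot-th)$. Since $G$ is curl-free, \eqref{eq:calculus} gives
\[
v=-\eta\,(-\Delta)^a\int_0^1h\cdot G^t\,dt,\qquad
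\eta\,(G^1-G)=\grads v-\int_0^1S_\eta(h\cdot G^t)\,dt .
\]
We have $D(G^1,G)=D(G^1,\xi)-D(G,\xi)-(\sigma-A(\xi))\cdot(G^1-G)$. Multiply by $\eta$ and integrate, using \eqref{eq:weak} and $\int\grads v=0$. This yields
\begin{multline*}
\int\eta\,D(G^1,G)=\int\big(\eta(\cdot+h)-\eta\big)D(G,\xi)\\
+\int_0^1\!\!\int\Big((\sigma-A(\xi))\cdot S_\eta(h\cdot G^t)+(-\Delta)^a(f\eta)\;h\cdot G^t\Big)dx\,dt .
\end{multline*}
Let $\Lambda_\xi(\eta,h)$ be obtained from the right side by replacing $\eta(\cdot+h)-\eta$ with $h\cdot\nabla\eta$, and $G^t$ with $G$. Since $f$ is Lipschitz,
\[
|(-\Delta)^a(f\eta)(x)|\le Cr^{s-1}(1+|x-z|/r)^{-d-1+s}.
\]
This bound, Taylor's formula and Lemma~\ref{lem:commutator} prove \eqref{eq:translation} with $\Lambda_\xi$ in place of $\Lambda$.

Finally, replace $h$ by $th$ and let $t\to0^+$. Translations are continuous in $L^p$, so
\begin{equation}\label{eq:limit}
\Lambda_\xi(\eta,h)=\lim_{t\to0^+}\frac1t\int\eta\,D\big(G(\cdot-th),G\big)\,dx .
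\end{equation}
Thus $\Lambda_\xi$ does not depend on $\xi$, and $\Lambda_0=\Lambda$.
\end{proof}

\begin{corollary}\label{cor:measure}
For $|h|\le2$,
\begin{equation}\label{eq:besov}
\|V(\cdot+h)-V\|_{L^2}^2\le C|h|,\qquad\|G(\cdot+h)-G\|_{L^p}\le C|h|^\gamma .
\end{equation}
Moreover, there is a finite nonnegative measure $\mu$ on $\partial\Omega$ such that
\begin{equation}\label{eq:mu}
\Lambda(\eta,h)=\int_{\partial\Omega}\eta\;h\cdot\nu\,d\mu\qquad\forall\eta\in C_c^\infty(\R^d),\ h\in\R^d .
\end{equation}
\end{corollary}

\begin{proof}
Every point has a neighborhood in which Proposition~\ref{prop:translation} applies to all small $h$ in an open cone. Every small vector is a difference of two such vectors of comparable length. By \eqref{eq:equiv}, the first bound in \eqref{eq:besov} therefore holds on compact sets. For large $|x|$ we have $|G|+|\nabla G|\le C|x|^{-d-s}$, whence $|V(x+h)-V(x)|^2\le C|h||x|^{-(d+s)p}$. This proves the first bound, and the second follows from \eqref{eq:holder}.

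By \eqref{eq:limit}, the distribution $\Lambda(\cdot,h)$ is nonnegative near any $z\in\partial\Omega$ with $h\cdot\nu(z)>0$. Away from $\partial\Omega$ it is nonnegative for both $h$ and $-h$, and so it vanishes. By linearity in $h$, we obtain $\Lambda(\eta,h)=\int\eta\,h\cdot n\,d\mu$ for a finite measure $\mu$ on $\partial\Omega$ and a unit field $n$. Let $h$ range over a countable dense set. For $\mu$-a.e.\ $z$, the inequality $h\cdot\nu(z)>0$ then implies $h\cdot n(z)\ge0$. This forces $n=\nu$.
\end{proof}

\section{Reduction to one variable}\label{sec:reduction}

By \eqref{eq:mu}, translations that are almost tangential cost little energy. We use this to select a large set of boundary points near which $V$ essentially depends on the normal variable only. We fix
\[
\beta=\frac{\alpha\gamma}{d+1+\alpha},\qquad\vartheta=\frac{\gamma\beta}2,\qquad\eps=\frac{\gamma\vartheta}8 .
\]
In this section, constants and smallness conditions on $r$ are uniform in $z\in\partial\Omega$.

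\subsection{The exceptional set}

\begin{lemma}\label{lem:good}
There is an integrable function $M\colon\partial\Omega\to[1,\infty]$ such that $Z=\{M=\infty\}$ has the size stated in Theorem~\ref{thm:main}, and such that for $z\in\partial\Omega\setminus Z$
\begin{align}
\fint_{B_r(z)}|V|^2&\le CM(z)\,r^{-2\eps},&&r\le1,\label{eq:g1}\\
\fint_{B_r(z)}|V(\cdot+h)-V|^2&\le CM(z)\,(|h|/r)^{1/2}r^{-2\eps},&&|h|\le r\le1.\label{eq:g2}
\end{align}
Moreover, if $r$ is small, $h\perp\nu(z)$ and $|h|\le3r$, then
\begin{equation}\label{eq:g3}
\fint_{B_{5r}(z)}|V(\cdot+h)-V|^2\le CM(z)\,r^{\beta-2\eps}.
\end{equation}
\end{lemma}

\begin{proof}
For a symmetric convex set $\mathcal C$ with nonempty interior, let
\[
\Theta_{\mathcal C}(x)=\fint_{2\mathcal C}|V(x+k)-V(x)|^2\,dk .
\]
Comparing with $V(x+k)$ and averaging over $k\in\mathcal C$, we find
\begin{equation}\label{eq:Theta}
|V(x+h)-V(x)|^2\le2^{d+1}\big(\Theta_{\mathcal C}(x)+\Theta_{\mathcal C}(x+h)\big)\qquad\forall h\in\mathcal C .
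\end{equation}

\noindent\textbf{Almost tangential translations.}
Let $t$ be small and $\rho=t^{\gamma/(d+1+\alpha)}$. Cover $\partial\Omega$ by $O(\rho^{1-d})$ balls $B_\rho(z_i)$, $z_i\in\partial\Omega$, such that the balls $B_{5\rho}(z_i)$ have bounded overlap. Set
\[
\mathcal C_i=\{k:|k|\le3t,\ |k\cdot\nu(z_i)|\le C_0\rho^\alpha t\}.
\]
We choose $C_0$ so that $\mathcal C_i$ contains every $k$ with $|k|\le3t$ that is tangent to $\partial\Omega$ at some point of $B_\rho(z_i)$.

Given $k\in2\mathcal C_i$, let $h_2=C_1\rho^\alpha t\,\nu(z_i)$ and $h_1=h_2-k$. If $C_1$ is large, both vectors satisfy $0<h_l\cdot\nu\le C\rho^\alpha t$ on $\partial\Omega\cap B_{5\rho}(z_i)$. With $y=x+h_2$ we have $V(x+k)-V(x)=V(y-h_1)-V(y-h_2)$. Apply \eqref{eq:translation} to $h_1$ and $h_2$ at scale $\rho$, with $\xi=0$ and a cut-off $0\le\eta_0\le1$ equal to one on $B_3$. By \eqref{eq:besov} and \eqref{eq:mu},
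\[
\int_{B_{2\rho}(z_i)}|V(\cdot+k)-V|^2\le C\rho^\alpha t\,\mu(B_{4\rho}(z_i))+Ct^{1+\gamma}\rho^{-2}.
\]
Averaging in $k$ and summing in $i$ gives
\begin{equation}\label{eq:tangential}
\sum_i\int_{B_{2\rho}(z_i)}\Theta_{\mathcal C_i}\le Ct\big(\rho^\alpha+t^\gamma\rho^{-d-1}\big)\le Ct^{1+\beta}.
\end{equation}

\noindent\textbf{Localization.}
By \eqref{eq:besov} and \eqref{eq:tangential}, the measure
\[
\mathfrak m=\sum_{t=1,\frac12,\frac14,\dots}t^\eps\Big(t^{-1}\Theta_{B_t}+t^{-1-\beta}\sum_i\mathbf 1_{B_{2\rho}(z_i)}\Theta_{\mathcal C_i}\Big)\,dx
\]
is finite; the inner sum is included only for small $t$. Define
\[
M(z)=1+\sup_{0<r\le2}r^{1+\eps-d}\,\mathfrak m(B_r(z)).
\]
Fubini's theorem gives $\int_{\partial\Omega}\mathfrak m(B_r(z))\,dS(z)\le Cr^{d-1}$. Summing over dyadic $r$ shows that $M$ is integrable. If $d=1$, then $M$ is bounded. If $d\ge2$, the size of $Z$ follows from the density theorem for Radon measures \cite[Theorem 6.9]{Ma}.

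Estimates \eqref{eq:g2} and \eqref{eq:g3} follow from \eqref{eq:Theta}, taking the dyadic $t$ with $t/2<|h|\le t$ and with $t/2<r\le t$, respectively. By \eqref{eq:g2}, the mean square oscillation of $V$ on $B_r(z)$ is at most $CM(z)r^{-2\eps}$. Telescoping the means over dyadic radii gives \eqref{eq:g1}.
\end{proof}

\subsection{The boundary density}

Given $z\in\partial\Omega\setminus Z$, we choose coordinates $x=(x',x_d)$ with $z=0$ and $\nu(z)=e_d$. If $d=1$, the variable $x'$ is absent. Let
\[
Q_r=\{|x'|<r,\ |x_d|<r\},\qquad W_r(x_d)=\fint_{|x'|<r}V(x',x_d)\,dx' .
\]
Fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For $\psi\in C_c^\infty(\{|x'|<2\})$ and $0<t\le r$ define
\begin{align*}
\mathcal I_{r,t}(\psi)&=\frac1{t\,r^{d-1}}\int\psi(x'/r)\chi(x_d/r)\,D\big(G(x-te_d),G(x)\big)\,dx,\\
\mu_r(\psi)&=\frac1{r^{d-1}}\int_{\partial\Omega}\psi(x'/r)\chi(x_d/r)\,e_d\cdot\nu\,d\mu .
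\end{align*}
We also fix one such function $\psi_0\ge0$, with unit integral and positive on $\{|x'|\le1\}$.

\begin{proposition}\label{prop:density}
We have $\mu=H\,dS$ with $H\in L^1(\partial\Omega)$. The density $H\ge0$ can be defined at every $z\in\partial\Omega\setminus Z$ so that, for small $r$ and $0<t\le r$,
\begin{align}
|\mu_r(\psi_0)-H(z)|&\le CM(z)\,r^{2\eps},\label{eq:d1}\\
\fint_{Q_{2r}}|V-W_r(x_d)|^2&\le CM(z)\,r^{\beta-2\eps},\label{eq:d2}\\
\int_{-r}^r|W_r(y-t)-W_r(y)|^2\,dy&\le C\big(H(z)+M(z)r^\eps\big)\,t .\label{eq:d3}
\end{align}
\end{proposition}

\begin{proof}
Write $M=M(z)$. Estimate \eqref{eq:d2} follows from \eqref{eq:g3} and Jensen's inequality. By \eqref{eq:holder}, \eqref{eq:g1} and \eqref{eq:g2}, and by \eqref{eq:besov} for radii larger than one,
\[
[\sigma]_{p',r}\le C(Mr^{-2\eps})^{1/p'},\qquad
\sup_{|k|\le t}[G(\cdot-k)-G]_{p,r}\le C(t/r)^{\gamma/2}(Mr^{-2\eps})^{1/p}.
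\]
Hence \eqref{eq:translation} with $\xi=0$ yields
\begin{equation}\label{eq:Imu}
|\mathcal I_{r,t}(\psi)-\mu_r(\psi)|\le CM(t/r)^{\gamma/2}r^{-2\eps}\le CMr^{2\eps}\qquad\text{if }t\le r^{1+\vartheta}.
\end{equation}

\noindent\textbf{Existence of the density.}
Suppose that $\int\psi=0$, and let
\[
D_t=D(G(\cdot-te_d),G)=F(G(\cdot-te_d))+(p-1)F(G)-\sigma\cdot G(\cdot-te_d).
\]
For $h\perp e_d$ with $|h|\le3r$, H\"older's inequality, \eqref{eq:holder}, \eqref{eq:g1} and \eqref{eq:g3} give
\[
\fint_{Q_{2r}}|D_t(\cdot+h)-D_t|\le CMr^{\gamma\beta-2\eps}.
\]
In $\mathcal I_{r,t}(\psi)$ we may subtract from $D_t$ its average over $\{|x'|<r\}$. Thus $|\mathcal I_{r,t}(\psi)|\le CM(r/t)r^{\gamma\beta-2\eps}$. Taking $t=r^{1+\vartheta}$ in \eqref{eq:Imu}, we conclude that $|\mu_r(\psi)|\le CMr^{2\eps}$.

For small $r$, the set $\partial\Omega\cap Q_{2r}$ lies in $\{|x_d|<r/2\}$. Therefore, if $r/2\le r'\le r$,
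\[
\mu_r(\psi_0)-\mu_{r'}(\psi_0)=\mu_r\big(\psi_0-(r/r')^{d-1}\psi_0(r\,\cdot/r')\big)=O(Mr^{2\eps}).
\]
So $\mu_r(\psi_0)$ has a limit $H(z)$ as $r\to0$, and \eqref{eq:d1} holds.

The same bounds show that $r^{1-d}\mu(B_r(z))\le CM(z)$. Since $\partial\Omega$ is $C^1$, the measures $r^{1-d}\mu(B_r(z))\,dS(z)$ converge weakly to a positive multiple of $\mu$. It follows that $\mu\le CM\,dS$. By Lebesgue's differentiation theorem, the density of $\mu$ equals $H$ almost everywhere.

\noindent\textbf{Proof of \eqref{eq:d3}.}
By Jensen's inequality and \eqref{eq:equiv}, the left side is at most $Ct\,\mathcal I_{r,t}(\psi_0)$. If $t\le r^{1+\vartheta}$, then \eqref{eq:Imu} and \eqref{eq:d1} bound it by $C(H+Mr^{2\eps})t$.

Otherwise let $\rho=t^{1/(1+\vartheta)}$, so that $r<\rho\le r^{1/2}$. The case just proved applies to $W_\rho$. Telescoping \eqref{eq:d2} over dyadic scales between $r$ and $\rho$ gives
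\[
\int_{-2r}^{2r}|W_r-W_\rho|^2\le CM\rho^{1+\beta-2\eps}=CMt\rho^{\beta-2\eps-\vartheta}\le CMt\rho^{2\eps}.
\]
Since $\rho^{2\eps}\le r^\eps$, the proof is complete.
\end{proof}

\section{Blow-up analysis}\label{sec:blowup}

We fix $z\in\partial\Omega\setminus Z$, keep the coordinates above, and write $H=H(z)$. Constants may now depend on $z$.

\subsection{Compactness}

Let $m_r=\fint_{Q_r}V$. By \eqref{eq:d2} and \eqref{eq:d3}, for small $r$
\begin{equation}\label{eq:osc}
\fint_{Q_r}|V-m_r|^2\le C(H+r^\eps).
\end{equation}
As $V\in L^2$, the left side is bounded for all $r>0$. Consequently,
\begin{equation}\label{eq:means}
|m_{Rr}-m_r|\le C\log(2R)\quad(R\ge1,\ r>0),\qquad|m_r|\le C|\log r|\quad(r\le\tfrac12).
\end{equation}
Set $\xi_r=P_{2/p}(m_r)$ and $\lambda_r=(1+|m_r|)^{2/p-1}$, and define
\[
V_r=V(r\cdot)-m_r,\qquad G_r=\frac{G(r\cdot)-\xi_r}{\lambda_r},\qquad\sigma_r=\lambda_r\big(\sigma(r\cdot)-A(\xi_r)\big).
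\]
Then $G_r=N_{2/p,r}(V_r)$ and $\sigma_r=N_{2/p',r}(V_r)$, where
\[
N_{b,r}(w)=(1+|m_r|)^{1-b}\big(P_b(m_r+w)-P_b(m_r)\big).
\]
By \eqref{eq:shift}, $|N_{b,r}(w)|\le C(1+|w|)^2$ for these two values of $b$.

\begin{lemma}\label{lem:compact}
\begin{enumerate}
\item For each $R\ge1$ there are fields $\bg_r$ that depend only on $x_d$, are bounded in $L^q(Q_R)$ for every $q<\infty$ as $r\to0$, and satisfy $\|G_r-\bg_r\|_{L^p(Q_R)}\le C_Rr^\eps$.
\item We have $[G_r]_{p,1}+[\sigma_r]_{p',1}\le C$.
\item Every sequence $r\to0$ has a subsequence along which either
\[
\text{\rm(I)}\quad m_r\to m_\infty\in\R^d\qquad\text{or}\qquad\text{\rm(II)}\quad|m_r|\to\infty,\quad m_r/|m_r|\to e_*,
\]
and along which $V_r\to w$ in $L^2_{\rm loc}$, $[G_r-\bg]_{p,1}\to0$ and $[\sigma_r-\bj]_{p',1}\to0$, with convergence also a.e. The limits depend only on $x_d$, and
\begin{equation}\label{eq:growth}
\fint_{-R}^R\big(|\bg|+|\bj|\big)\le C(1+|\log R|)^2\qquad\forall R>0 .
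\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $R$ and put $w_r(y)=W_{Rr}(ry)-m_r$. By \eqref{eq:d3}, for small $r$,
\[
\int_{-R}^R|w_r(y-t)-w_r(y)|^2\,dy\le Ct\qquad(0<t\le R),
\]
with $C$ independent of $R$. The means of $w_r$ are bounded by \eqref{eq:means}. Thus $w_r$ is bounded in $B^{1/2}_{2,\infty}(-R,R)$, which embeds compactly in $L^q(-R,R)$ for all $q<\infty$.

By \eqref{eq:d2}, $\|V_r-w_r\|^2_{L^2(Q_{2R})}\le C_Rr^{\beta-2\eps}$. Take $\bg_r=N_{2/p,r}(w_r)$. Then \eqref{eq:holder} and \eqref{eq:means} give
\[
\|G_r-\bg_r\|_{L^p(Q_R)}\le C_Rr^{\gamma(\beta-2\eps)}|\log r|^C\le C_Rr^\eps .
\]
This proves (1). The same argument applies to $\sigma_r$ in $L^{p'}$.

In particular, $\|G_r\|_{L^p(Q_1)}\le C$ for all $r>0$, the bound being immediate for $r$ away from zero. We have
\[
G_r=\frac{\lambda_{Rr}}{\lambda_r}\,G_{Rr}(\cdot/R)+N_{2/p,r}(m_{Rr}-m_r).
\]
So \eqref{eq:means} gives $(\fint_{Q_R}|G_r|^p)^{1/p}\le C\log^2(2R)$ for $R\ge1$, and similarly for $\sigma_r$. This proves (2), and shows that local convergence implies convergence in the norms $[\,\cdot\,]$.

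In both cases (I) and (II), the maps $N_{b,r}$ converge locally uniformly. A diagonal argument then gives the limits in (3). Finally, $\int_\R|w(y-t)-w(y)|^2dy\le Ct$ for all $t>0$. Hence $w$ has uniformly bounded mean square oscillation on the intervals $(-R,R)$. Since $|\bg|+|\bj|\le C(1+|w|)^2$, we obtain \eqref{eq:growth}.
\end{proof}

To follow $G$ across scales, fix $\phi\in C_c^\infty(B_1)$ with unit integral. With $r=e^{-L}$, let
\[
\overline G(L)=\int\phi(x)\,G(rx)\,dx,\qquad\mathsf b(L)=\overline G(L)\cdot e_d .
\]
Then
\begin{equation}\label{eq:Gbar}
|\overline G(L)-\xi_r|\le C\lambda_r,\qquad\overline G'(L)=\lambda_r\int\dv(x\phi)\,G_r\,dx .
\end{equation}
Since $G$ is curl-free, the $i$-th component of the last integral equals $\int\partial_i(x\phi)\cdot G_r$. For $i<d$, the field $\partial_i(x\phi)$ is orthogonal to functions of $x_d$, and so this component is $O(r^\eps)$ by Lemma~\ref{lem:compact}(1). The tangential components of $\overline G$ are therefore bounded as $L\to\infty$.

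If $|m_r|\to\infty$, then $\lambda_r=o(|\xi_r|)$. Thus, along any sequence $r\to0$, we have $|\mathsf b|\to\infty$ if and only if $|m_r|\to\infty$, and in that case
\begin{equation}\label{eq:direction}
\xi_r=(1+o(1))\,\mathsf b\,e_d+o(|\mathsf b|),\qquad\lambda_r=(1+o(1))\,|\mathsf b|^{1-p/2}.
\end{equation}
In particular, $e_*=\pm e_d$ in case (II).

\subsection{The limit problem}

For a function $g$ on $\R$, write $g_\pm(\ell)=g(\pm e^\ell)$. We introduce
\begin{equation}\label{eq:kernel}
\kk(\ell)=\frac{\sin\pi a}\pi\,\frac{e^{a\ell}}{1+e^\ell},\qquad
\omega(y)=-c_s\Big(\log|y|+\pi\tan\frac{\pi s}2\;\mathbf 1_{\{y<0\}}\Big),
\end{equation}
and $\check\kk(\ell)=\kk(-\ell)$. The kernel $\kk$ is positive, decays exponentially and has unit integral.

\begin{lemma}\label{lem:limit}
Consider a subsequence as in Lemma~\ref{lem:compact}(3), and let $g=\bg\cdot e_d$ and $j=\bj\cdot e_d$. The tangential components of $\bg$ are constant, and
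\begin{equation}\label{eq:averaging}
g_-=\kk*g_+,\qquad j_+=\check\kk*j_- .
\end{equation}
In case {\rm(I)}, if $\bg$ is constant then $H=0$. In case {\rm(II)}, there is $c\in\R$ such that
\begin{equation}\label{eq:caseII}
\bg=\mathrm{const}+c\,\omega(x_d)\,e_d,\qquad H=\frac{p-1}2\,\Gamma(1+s)^2c^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion holds because $\bg$ is curl-free and depends only on $x_d$. Let $\varphi_\pm\in C_c^\infty(\{\pm x_d>0\})$. For small $r$, \eqref{eq:calculus} and \eqref{eq:weak} give
\[
\int G_r\,(-\Delta)^a\varphi_-=0,\qquad\int\sigma_r\cdot\grads\varphi_+=r^s\lambda_r\int f(r\cdot)\,\varphi_+ .
\]
The last term tends to zero, and we may pass to the limit. Integration in $x'$ turns $(-\Delta)^a$ and $e_d\cdot\grads$ into their one-dimensional versions, and annihilates the other components of $\grads$. Hence $(-\Delta)^ag=0$ in $(-\infty,0)$ and $\grads j=0$ in $(0,\infty)$. By \eqref{eq:growth} and Lemma~\ref{lem:mellin}, we obtain \eqref{eq:averaging}.

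Next we pass to the limit in the energy. Since $D(G,\xi_r)\simeq|V-m_r|^2$, estimate \eqref{eq:translation} with $\xi=\xi_r$ and $h=rte_d$ gives
\begin{equation}\label{eq:uniform}
|\mathcal I_{r,rt}(\psi_0)-\mu_r(\psi_0)|\le Ct+C\sup_{|k|\le t}[G_r(\cdot-k)-G_r]_{p,1}\qquad(0<t\le1).
\end{equation}
The functions $D(G(rx-rte_d),G(rx))$ are bounded by $C|V_r(x-te_d)-V_r(x)|^2$, which converges in $L^1_{\rm loc}$. They converge a.e., and hence in $L^1_{\rm loc}$, to a function $\mathcal D_t(x_d)$. Let first $r\to0$ and then $t\to0$ in \eqref{eq:uniform}. By \eqref{eq:d1},
\begin{equation}\label{eq:Hlimit}
H=\lim_{t\to0^+}\frac1t\int_\R\chi(y)\,\mathcal D_t(y)\,dy .
\end{equation}
In case (I) with $\bg$ constant, $\mathcal D_t=0$ and so $H=0$.

In case (II), we have $\lambda_r/|\xi_r|\to0$ and $\lambda_r^2|\xi_r|^{p-2}\to1$. Taylor expansion around $\xi_r$, with $e_*=\pm e_d$, gives
\[
j=(p-1)g,\qquad\mathcal D_t(y)=\frac{p-1}2\,|g(y-t)-g(y)|^2 .
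\]
By \eqref{eq:averaging} and Lemma~\ref{lem:omega}, $g=\mathrm{const}+c\,\omega$. The value of $H$ follows from \eqref{eq:Hlimit}, the change of variables $y\mapsto ty$, and \eqref{eq:omega}.
\end{proof}

We can now determine the growth of $G$. The first step uses that both relations in \eqref{eq:averaging} are averages with a positive kernel.

\begin{proposition}\label{prop:growth}
Assume $H>0$. Then $|\mathsf b(L)|\to\infty$ as $L\to\infty$, and the constant $c$ in \eqref{eq:caseII} is the same for all subsequences. If we set
\[
\tau(z)=c\,\big(\tfrac p2c_s|c|\big)^{2/p-1},
\]
then $H=C_{s,p}|\tau(z)|^p$ and, as $L\to\infty$,
\begin{equation}\label{eq:rates}
\frac{\mathsf b(L)}{L^{2/p}}\to\frac{p\,c_s}2\,\tau(z),\qquad\frac{c\,\lambda_r}{L^{2/p-1}}\to\tau(z).
\end{equation}
\end{proposition}

\begin{proof}
\noindent\textbf{The function $\mathsf b$ is unbounded.}
Suppose that it is bounded as $L\to\infty$. Then so is $m_r$, and $\fint_{Q_r}|G|^p\le C$ for all $r>0$. Let $\mathcal G$ be the set of limit points of $G(r\cdot)$ in $L^p_{\rm loc}$ as $r\to0$. By Lemma~\ref{lem:compact}, $\mathcal G$ is nonempty and compact. It is also invariant under dilations.

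Each element of $\mathcal G$ has the form $(\xi',U(x_d))$, with $\xi'$ constant and $\fint_{-R}^R|U|^p\le C$ for all $R>0$. Let $\mathsf a(t)=A(\xi',t)\cdot e_d$, a strictly increasing function. Since $\kk$ has unit integral, \eqref{eq:averaging} becomes
\[
U_-=\kk*U_+,\qquad\mathsf a(U_+)=\check\kk*\mathsf a(U_-).
\]
The functional $(\kk*U_+)(0)$ is continuous on $\mathcal G$. Consider an element at which it attains its maximum $U^*$. By dilation invariance, $U_-\le U^*$ on all of $\R$. The second relation then gives $U_+\le U^*$. But $(\kk*U_+)(0)=U^*$ and $\kk>0$, so $U_+\equiv U^*$, and hence $U_-\equiv U^*$. This limit is constant, and Lemma~\ref{lem:limit} yields $H=0$, a contradiction.

\noindent\textbf{The rate of growth.}
Define $c_*>0$ by $H=\frac{p-1}2\Gamma(1+s)^2c_*^2$. Since $y\,\omega'(y)=-c_s$, we have $\int\dv(x\phi)\,\omega(x_d)\,dx=c_s$. By \eqref{eq:Gbar}, \eqref{eq:direction} and \eqref{eq:caseII}, every sequence $L\to\infty$ with $|\mathsf b(L)|\to\infty$ has a subsequence along which
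\begin{equation}\label{eq:ode}
|\mathsf b|^{p/2-1}\,\mathsf b'\to c_s\,c,\qquad|c|=c_* .
\end{equation}
Hence there are $L_0$ and $b_0>0$ such that $\mathsf b'(L)\ne0$ whenever $L\ge L_0$ and $|\mathsf b(L)|\ge b_0$.

As $\mathsf b$ is unbounded, there is $L_1\ge L_0$ with $|\mathsf b(L_1)|>b_0$ and $|\mathsf b|'(L_1)>0$. Then $|\mathsf b|'$ stays positive on $[L_1,\infty)$. So $\mathsf b$ has eventually a fixed sign, $|\mathsf b|\to\infty$, and $c=c_*\sgn\mathsf b$ for all subsequences. Now \eqref{eq:ode} gives $(|\mathsf b|^{p/2})'\to\frac p2c_sc_*$ as $L\to\infty$. Integrating and using \eqref{eq:direction}, we obtain \eqref{eq:rates}. Finally, $|\tau(z)|^p=c_*^2(\frac p2c_s)^{2-p}$, which gives $H=C_{s,p}|\tau(z)|^p$.
\end{proof}

\subsection{Nontangential convergence}

To pass from integral to pointwise convergence we need an interior estimate. Its proof uses the reduction of \cite{SSS}.

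\begin{lemma}\label{lem:interior}
The functions $G$ and $u$ are continuous in $\Omega$. There is $\alpha'>0$ such that, for every compact $E\subset\{x_d>0\}$ and all small $r$,
\[
\|G(r\cdot)\|_{C^{\alpha'}(E)}\le C_E|\log r|^{2/p}.
\]
\end{lemma}

\begin{proof}
Let $B$ be a ball with $4B\Subset\{x_d>0\}$, so that $4B\subset\Omega/r$ for small $r$. Let $\eta\in C_c^\infty(4B)$ equal one on $3B$. For $\varphi\in C_c^\infty(2B)$,
\[
\nabla\varphi=\grads\big(\eta(-\Delta)^a\varphi\big)+\grads\big((1-\eta)(-\Delta)^a\varphi\big).
\]
The supports of $\varphi$ and $1-\eta$ are separated. Hence the last term is bounded by $C\|\varphi\|_{L^1}(1+|x|)^{-d-\kappa}$. Using \eqref{eq:weak} for the first term, we get
\begin{align*}
\Big|\int\sigma(r\cdot)\cdot\nabla\varphi\Big|
&\le r^s\Big|\int(-\Delta)^a\big(\eta f(r\cdot)\big)\,\varphi\Big|+C[\sigma(r\cdot)]_{p',1}\|\varphi\|_{L^1}\\
&\le C|\log r|^{2/p'}\|\varphi\|_{L^1},
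\end{align*}
by \eqref{eq:means} and Lemma~\ref{lem:compact}(2).

Since $G$ is curl-free, $G(r\cdot)=\nabla v$ in $2B$ for some $v\in W^{1,p}(2B)$. We have just shown that $\|\Delta_pv\|_{L^\infty(2B)}\le C|\log r|^{2/p'}$, where $\Delta_p$ is the classical $p$-Laplacian. Also $\|\nabla v\|_{L^p(2B)}\le C|\log r|^{2/p}$. The bound follows from the interior estimate \cite{DB,To}
\[
\|\nabla v\|_{C^{\alpha'}(B)}\le C\big(\|\nabla v\|_{L^p(2B)}+\|\Delta_pv\|_{L^\infty(2B)}^{1/(p-1)}\big).
\]
The same argument without rescaling shows that $G$ is continuous in $\Omega$. By \eqref{eq:calculus}, so is $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\tau(z)=0$ if $H=0$. With $L=|\log r|$, we claim that
\begin{equation}\label{eq:claim}
\frac{u(rx)}{r^sL^{2/p-1}}\to\tau(z)\,x_d^s,\qquad\frac{G(rx)}{L^{2/p}}\to\frac{p\,c_s}2\,\tau(z)\,e_d
\end{equation}
as $r\to0$, locally uniformly in $\{x_d>0\}$. The nontangential limits follow by taking $r$ to be the distance to the boundary. Then $\tau$ is measurable, and
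\begin{equation}\label{eq:Htau}
H=C_{s,p}|\tau|^p\qquad\text{on }\partial\Omega\setminus Z
\end{equation}
shows that $\tau\in L^p(\partial\Omega)$.

The second limit in \eqref{eq:claim} holds in $L^p_{\rm loc}$. If $H>0$, this follows from Lemma~\ref{lem:compact}(2), \eqref{eq:direction} and \eqref{eq:rates}. If $H=0$, it follows from \eqref{eq:osc}, which makes $m_r$ bounded. Lemma~\ref{lem:interior} and the Arzel\`a--Ascoli theorem make the convergence locally uniform in $\{x_d>0\}$.

For the first limit, fix $\varphi_-\in C_c^\infty(\{x_d<0\})$ with unit integral, and set
\[
\mathcal K\Sigma(x)=\int\Big(K(x-y)-\int K(\tilde x-y)\,\varphi_-(\tilde x)\,d\tilde x\Big)\cdot\Sigma(y)\,dy .
\]
For $x$ in a bounded set, the kernel is $O(|x-y|^{s-d}(1+|y|)^{-1})$, and it has zero integral in $y$. For small $r$, the function $u(r\cdot)$ vanishes on the support of $\varphi_-$. So \eqref{eq:calculus} gives
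\begin{equation}\label{eq:rep}
r^{-s}u(r\cdot)=\mathcal K\big(G(r\cdot)-\xi\big)\qquad\forall\xi\in\R^d .
\end{equation}
Fix $q>\max\{p,d/s\}$ and compact sets $E,E'\subset\{x_d>0\}$, with $E$ in the interior of $E'$. The kernel bound implies
\begin{equation}\label{eq:Kbounds}
\|\mathcal K\Sigma\|_{L^1(B_R)}\le C_R[\Sigma]_{p,1},\qquad
\|\mathcal K\Sigma\|_{L^\infty(E)}\le C\big(\|\Sigma\|_{L^q(E')}+[\Sigma]_{p,1}\big).
\end{equation}

\noindent\textbf{The case $H>0$.}
Consider a subsequence as in Lemma~\ref{lem:compact}(3); it is of type (II). On $E'$, the difference $G_r-\bg_r$ is $O(r^\eps)$ in $L^p$. By Lemma~\ref{lem:interior}, it is $O(L^C)$ in $L^{2q}$. By interpolation it tends to zero in $L^q$. Since $\bg_r$ is bounded in $L^{2q}$, we get $G_r\to\bg$ in $L^q(E')$.

By \eqref{eq:rep} and \eqref{eq:Kbounds}, the functions $u(r\cdot)/(r^s\lambda_r)=\mathcal KG_r$ converge to $u_\infty=\mathcal K\bg$ in $L^1_{\rm loc}(\R^d)$ and uniformly on $E$. The limit vanishes in $\{x_d<0\}$. By \eqref{eq:calculus}, \eqref{eq:caseII} and \eqref{eq:omega},
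\[
\nabla u_\infty=(-\Delta)^a\bg=c\,s\,(x_d)_+^{s-1}e_d .
\]
Thus $u_\infty=c\,(x_d)_+^s$ for every subsequence, and \eqref{eq:rates} proves the claim.

\noindent\textbf{The case $H=0$.}
By \eqref{eq:osc}, there is $m_0$ with $\fint_{Q_r}|V-m_0|^2\le Cr^\eps$. Let $\xi_0=P_{2/p}(m_0)$. By \eqref{eq:holder}, $[G(r\cdot)-\xi_0]_{p,1}$ is bounded by a positive power of $r$. Interpolating with Lemma~\ref{lem:interior}, so is $\|G(r\cdot)-\xi_0\|_{L^q(E')}$. By \eqref{eq:rep} and \eqref{eq:Kbounds}, $|u(rx)|\le Cr^{s+\eps'}$ on $E$ for some $\eps'>0$. This proves the claim with $\tau(z)=0$.
\end{proof}

\section{Domain variations}\label{sec:variations}

It remains to identify $\Lambda$ with the derivative of the energy under deformations of the domain.

\begin{proof}[Proof of Theorem~\ref{thm:pohozaev}]
For $v\in X^{s,p}$, let $\Lambda_v$ be given by \eqref{eq:Lambda} with $\grads v$ and $A(\grads v)$ in place of $G$ and $\sigma$. Set $\mathcal L(v)=\sum_i\Lambda_v(Y_i,e_i)$. By Lemma~\ref{lem:commutator}, $\mathcal L$ is continuous on $X^{s,p}$ and bounded on bounded sets. By \eqref{eq:mu}, Proposition~\ref{prop:density} and \eqref{eq:Htau},
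\begin{equation}\label{eq:Lu}
\mathcal L(u)=C_{s,p}\int_{\partial\Omega}|\tau|^p\,Y\cdot\nu\,dS .
\end{equation}

For $v\in C_c^\infty(\R^d)$ we have $\sum_iS_{Y_i}(e_i\cdot\grads v)=(Y\cdot\nabla)\grads v-\grads(Y\cdot\nabla v)$. An integration by parts then gives
\[
\mathcal L(v)=-\int A(\grads v)\cdot\grads(Y\cdot\nabla v)+\int f\;Y\cdot\nabla v .
\]
Since $\partial_t(v\circ T_{-t})=-Y\cdot\nabla(v\circ T_{-t})$, it follows that
\begin{equation}\label{eq:flow}
J(v\circ T_{-t})=J(v)+\int_0^t\mathcal L(v\circ T_{-t'})\,dt' .
\end{equation}
The maps $v\mapsto v\circ T_{-t}$ form a strongly continuous group on $X^{s,p}$, by interpolation between $L^p$ and $W^{1,p}$. Hence \eqref{eq:flow} extends to all $v\in X^{s,p}$ by density.

The function $u\circ T_{-t}$ is admissible in $T_t(\Omega)$, so
\[
\mathcal E(T_t(\Omega))\le\mathcal E(\Omega)+t\mathcal L(u)+o(t).
\]
Conversely, write the minimizer in $T_t(\Omega)$ as $v_t\circ T_{-t}$, with $v_t\in\Xsp$. The family $v_t$ is bounded for small $t$, and \eqref{eq:flow} gives $J(v_t)\le J(u)+C|t|$. By \eqref{eq:weak}, $J(v_t)-J(u)=\int D(\grads v_t,G)$. So \eqref{eq:equiv} and \eqref{eq:holder} imply $v_t\to u$ in $X^{s,p}$. Using \eqref{eq:flow} again,
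\[
\mathcal E(T_t(\Omega))=J(v_t)+t\mathcal L(u)+o(t)\ge\mathcal E(\Omega)+t\mathcal L(u)+o(t).
\]
Together with \eqref{eq:Lu}, this proves \eqref{eq:hadamard}.

Finally, take $Y(x)=x$ on a large ball centered at the origin. For small $t$ we have $u\circ T_{-t}=u(e^{-t}\cdot)$, and therefore
\[
J(u\circ T_{-t})=\frac{e^{(d-sp)t}}p\int|G|^p\,dx-e^{dt}\int_\Omega f(e^tx)\,u(x)\,dx .
\]
Differentiate at $t=0$, and use \eqref{eq:flow}, \eqref{eq:Lu} and $\int|G|^p=\int fu$. This gives \eqref{eq:pohozaev}.
\end{proof}

\section{A lower bound for finite element approximation}\label{sec:FE}

The boundary profile limits the accuracy of piecewise polynomial approximation, however the discrete solution is computed. Let $\{\mathcal T_h\}$ be simplicial meshes that cover $\{x\in\Omega:\delta(x)>h\}$. Assume that every element has diameter at most $h$ and contains a ball of radius $c_0h$.

\begin{corollary}\label{cor:FE}
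For each $h$, let $v_h\in X^{s,p}$ have compact support and be a polynomial of degree at most $n$ on each element of $\mathcal T_h$. There is $c>0$, depending only on $d,s,p,n,c_0$ and $\Omega$, such that
\[
\liminf_{h\to0}\frac{\|\grads(u-v_h)\|_{L^p(\R^d)}}{h^{1/p}\,|\log h|^{2/p-1}}\ge c\,\|\tau\|_{L^p(\partial\Omega)} .
\]
\end{corollary}

\begin{proof}
For $z\in\partial\Omega$, let $\epsilon_h(z)$ be the infimum of $\|u-P\|_{L^p(B)}^p$ over polynomials $P$ of degree at most $n$ and balls $B\subset B_h(z+3h\nu(z))$ of radius $c_0h$. The function $x_d^s$ is not a polynomial on any ball in $\{x_d>0\}$. So \eqref{eq:claim} and compactness of the set of rescaled balls give
\begin{equation}\label{eq:FElower}
\liminf_{h\to0}h^{-d-sp}|\log h|^{p-2}\epsilon_h(z)\ge c\,|\tau(z)|^p\qquad\forall z\in\partial\Omega\setminus Z .
\end{equation}
For small $h$, the element containing $z+3h\nu(z)$ contains one of these balls $B$. Take $P=v_h+\fint_Bv$ on it, where $v=u-v_h$. Then
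\[
\epsilon_h(z)\le C\fint_{|y|\le2h}\int_{B_{4h}(z)}|v(x+y)-v(x)|^p\,dx\,dy .
\]
Integrating in $z$ and using \eqref{eq:modulus}, we obtain $\int_{\partial\Omega}\epsilon_h\,dS\le Ch^{d-1+sp}\|\grads v\|_{L^p}^p$. The result follows from \eqref{eq:FElower} and Fatou's lemma.
\end{proof}

\begin{remark}
By Corollary~\ref{cor:main}, the lower bound is positive for $f\equiv1$. For $p\ge2$ and $s\ge1/p'$, the power $h^{1/p}$ is the one in the interpolation estimate obtained in \cite{BR} on polytopes. In $C^{1,\alpha}$ domains, therefore, a higher algebraic rate in the $X^{s,p}$ norm cannot be reached on quasi-uniform meshes, even with smooth data and high polynomial degree.
\end{remark}

\appendix
\section{One-dimensional calculations}\label{app}

In this appendix $d=1$, and $\kk$ and $\omega$ are given by \eqref{eq:kernel}. Euler's beta integral gives
\begin{equation}\label{eq:khat}
\int_\R\kk(\ell)\,e^{-\zeta\ell}\,d\ell=\frac{\sin\pi a}{\sin\pi(a-\zeta)},\qquad a-1<\operatorname{Re}\zeta<a .
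\end{equation}
We consider functions $g$ with $\fint_{-R}^R|g|\le C(1+|\log R|)^2$ for all $R>0$. For these, $g_\pm$ are tempered distributions.

\begin{lemma}\label{lem:mellin}
If $(-\Delta)^ag=0$ in $(-\infty,0)$, then $g_-=\kk*g_+$. If $\grads g=0$ in $(0,\infty)$, then $g_+=\check\kk*g_-$.
\end{lemma}

\begin{proof}
For $\theta\in(0,1)$, consider the Marchaud derivatives
\[
\partial_\pm^\theta g(y)=\frac\theta{\Gamma(1-\theta)}\int_0^\infty\frac{g(y)-g(y\mp t)}{t^{1+\theta}}\,dt,
\]
whose symbols are $(\pm i\xi)^\theta$. We have
\[
(-\Delta)^a=\frac{\partial_+^{2a}+\partial_-^{2a}}{2\cos\pi a},\qquad\grads=\frac{\partial_+^s-\partial_-^s}{2\sin(\pi s/2)}.
\]
Let $\zeta\in i\R$ and $\mathsf B_\theta=\Gamma(1+\zeta)\Gamma(\theta-\zeta)/\pi$, which is nonzero. At $y=1$, the beta integral and the reflection formula give
\begin{align*}
\partial_+^\theta y_+^\zeta&=\mathsf B_\theta\sin\pi(\theta-\zeta),&\partial_-^\theta y_+^\zeta&=-\mathsf B_\theta\sin\pi\zeta,\\
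\partial_+^\theta y_-^\zeta&=-\mathsf B_\theta\sin\pi\theta,&\partial_-^\theta y_-^\zeta&=0 .
\end{align*}
Therefore, at $y=1$,
\begin{equation}\label{eq:symbols}
\begin{aligned}
(-\Delta)^ay_+^\zeta&=\mathsf B_{2a}\sin\pi(a-\zeta),&\quad(-\Delta)^ay_-^\zeta&=-\mathsf B_{2a}\sin\pi a,\\
\grads y_+^\zeta&=\mathsf B_s\sin\pi(a+\zeta),&\grads y_-^\zeta&=-\mathsf B_s\sin\pi a .
\end{aligned}
\end{equation}

By homogeneity, $e^{2a\ell}((-\Delta)^ag)(-e^\ell)=(\mathsf T_1*g_-+\mathsf T_2*g_+)(\ell)$. Outside the origin, the distributions $\mathsf T_1$ and $\mathsf T_2$ are smooth and decay exponentially with all their derivatives. So the convolution theorem applies. By \eqref{eq:symbols} and reflection, their Fourier transforms at the frequency $\zeta/i$ are $\mathsf B_{2a}\sin\pi(a-\zeta)$ and $-\mathsf B_{2a}\sin\pi a$. The first is smooth and never vanishes. Dividing by it and using \eqref{eq:khat} proves the first assertion. The second follows in the same way from the second line of \eqref{eq:symbols}.
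\end{proof}

\begin{lemma}\label{lem:omega}
If $g_-=\kk*g_+$ and $g_+=\check\kk*g_-$, then $g=\mathrm{const}+c\,\omega$ for some $c\in\R$. Moreover,
\begin{equation}\label{eq:omega}
(-\Delta)^a\omega=s\,y_+^{s-1},\qquad\int_\R|\omega(y-t)-\omega(y)|^2\,dy=\Gamma(1+s)^2\,|t| .
\end{equation}
\end{lemma}

\begin{proof}
We have $g_+=\check\kk*\kk*g_+$. By \eqref{eq:khat}, the Fourier transform of $\check\kk*\kk$ is $\sin^2\pi a/(\sin^2\pi a+\sinh^2\pi\xi)$. One minus this function vanishes only at $\xi=0$, and there to second order. So $g_+(\ell)=c_0+c_1\ell$. Differentiating \eqref{eq:khat} at $\zeta=0$, we get $g_-(\ell)=c_0+c_1(\ell+\pi\cot\pi a)$. Since $\cot\pi a=\tan(\pi s/2)$, the first assertion follows.

The Fourier transform of $\omega'$ is
\[
\pi c_s\big(i\sgn\xi+\tan\tfrac{\pi s}2\big)=\Gamma(1+s)\,e^{i\pi a\sgn\xi}.
\]
Plancherel's identity gives the second formula in \eqref{eq:omega}. Multiplying by $|\xi|^{1-s}$ gives $\Gamma(1+s)(i\xi)^{1-s}$, which is the transform of $(y_+^s)''$. Thus $(-\Delta)^a\omega-s\,y_+^{s-1}$ is constant. It is also homogeneous of degree $s-1$, and so it vanishes.
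\end{proof}

\end{document}
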